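\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Euler limit for Sobolev data]{Incompressible Euler limit from the Boltzmann equation with diffuse boundary condition for Sobolev data}
\author{Claude}
\date{Autonomous unpublished manuscript}
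\maketitle

\begin{abstract}
Existing derivations of the three-dimensional incompressible Euler equations from the Boltzmann equation with diffuse reflection require the flow to be analytic near the wall. We remove this assumption. Every $H^3$ Euler flow in the half space is a strong limit of Boltzmann solutions with suitably prepared initial data, on a time interval determined by the traces of its velocity and pressure on the wall. The main step is the same statement for the unforced Navier--Stokes equations with the no-slip condition. The preparation consists of a thin, fast jet along the wall, whose energy vanishes in the limit. The jet points in a Diophantine direction, and it is joined to the outer flow by a layer that varies slowly in the logarithm of the distance to the wall. We prove that it keeps the three-dimensional Prandtl layer close to a concave shear flow, and that the remaining instabilities consume an arbitrarily small part of the radius of analyticity.
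\end{abstract}

\tableofcontents

\section{Introduction}

One part of Hilbert's sixth problem is to derive the equations of fluid mechanics from kinetic theory. When the gas is confined by a wall, the derivation must also produce the boundary condition, and this is least understood for an ideal fluid. The purpose of this paper is to derive the three-dimensional incompressible Euler equations from the Boltzmann equation with a diffusely reflecting wall, for flows of finite Sobolev regularity.

We work in $\Omega=\T^2\times\R_+\ni(x,y)$, where $\T=\R/2\pi\mathbb Z$. With Mach and Strouhal numbers $\e$ and Knudsen number $\kappa\e$, the hard sphere Boltzmann equation reads
\begin{equation}\label{B}
\e\p_tF+v\cdot\nabla F=\frac1{\kappa\e}Q_B(F,F).
\end{equation}
Write $\cM_u=(2\pi)^{-3/2}e^{-|v-u|^2/2}$. The diffuse reflection condition is
\begin{equation}\label{diffuse}
F(t,x,0,v)=\sqrt{2\pi}\,\cM_0(v)\int_{v_3'<0}F(t,x,0,v')|v_3'|\,dv'\qquad\text{for }v_3>0 .
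\end{equation}
The Reynolds number is $1/\kappa$. As $\e,\kappa\downarrow0$ one expects $F\approx\cM_{\e u^E}$, where
\begin{equation}\label{E}
\p_tu^E+u^E\cdot\nabla u^E+\nabla p^E=0,\qquad\dv u^E=0,\qquad u_3^E|_{y=0}=0 .
\end{equation}
However, $\cM_{\e u}$ satisfies \eqref{diffuse} only if $u$ vanishes on the wall. Jang and Kim \cite{JK} therefore expand $F$ around a solution of
\begin{equation}\label{NS}
\p_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad\dv u=0,\qquad u|_{y=0}=0,
\end{equation}
with $\nu=\eta_0\kappa$ and $\eta_0$ the viscosity coefficient of the gas. Their kinetic estimates need only polynomial bounds in $1/\nu$ on this solution. Analyticity enters when $\nu\downarrow0$, because the boundary layer of \eqref{NS} may amplify a tangential frequency $\xi$ by a factor $e^{c|\xi|t}$. For the same reason, their time of validity shrinks with the radius of analyticity, and the result does not pass to smooth flows by approximation.

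\begin{theorem}[Informal statement]\label{informal}
Let $u_{in}\in H^3(\Omega)$ be divergence free and tangent to the wall, and let $u^E$ be the corresponding Euler flow. Let $T=c/\|u_{in}\|_{H^3}$, where $c$ is an absolute constant. There are smooth solutions $u^\nu$ of \eqref{NS} such that
\[
\sup_{0\le t\le T}\|u^\nu(t)-u^E(t)\|_{L^2(\Omega)}\to0\qquad\text{as }\nu\downarrow0 .
\]
For a suitable relation between $\e$ and $\kappa$, the well-prepared solutions of \eqref{B}--\eqref{diffuse} built on $u^\nu$ satisfy
\[
\sup_{0\le t\le T}\bigg\|\frac{F-\cM_{\e u^E}}{\e\,\cM_0^{1/4}}\bigg\|_{L^2(\Omega\times\R^3)}\to0 .
\]
\end{theorem}

Theorems \ref{mainNS} and \ref{mainB} give the precise statements, with a sharper time $T$.

\begin{remark}
There is no force, no symmetry and no smallness assumption, and the Euler flow is not required to be analytic or irrotational anywhere. To our knowledge, this is the first result in which general three-dimensional Sobolev flows are obtained from either \eqref{B}--\eqref{diffuse} or \eqref{NS}.
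\end{remark}

\begin{remark}
The initial data $u^\nu(0)$ are constructed. They converge to $u_{in}$ in $L^2$, as in Kato's formulation of the inviscid limit \cite{Kato}, but in general they are unbounded in $L^\infty$. We do not prove convergence for \emph{every} family of data converging in $L^2$, and in general we do not reach the whole lifespan of $u^E$. The relation between $\e$ and $\kappa$ is exponential, as in \cite{JK}.
\end{remark}

We recall the closest earlier work. For specular reflection, and for Maxwell reflection with a vanishing accommodation coefficient, the Euler limit follows from the relative entropy method \cite{SR,BGP}. For diffuse reflection, the theorem of \cite{JK} was extended to flows with heat convection in \cite{CJK} and to the Prandtl expansion in \cite{KN}. Maxwell reflection is treated in \cite{JWWZ}. All of these results with strong accommodation use analytic data.

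For \eqref{NS}, the inviscid limit is known for a short time for analytic data \cite{SC,WWZ}, for vorticity vanishing near the wall \cite{Mae,FTZ}, and for data analytic near the wall \cite{KVW,FW,BNNT}. In two dimensions it is also known for Gevrey perturbations of concave layers \cite{GMM1,GMM2}. In Sobolev spaces, Prandtl expansions are unstable \cite{Gre,GN}, and in three dimensions even monotone Prandtl layers are linearly ill-posed unless the direction of the flow is independent of the height \cite{LWY}.

\subsection{A jet along the wall}

We approximate $u^E$ by analytic Euler flows, which exist on a common time interval. Their radii of analyticity $\sigma$ tend to zero. We therefore need a boundary layer whose instabilities grow at most like $e^{\gamma|\xi|t}$, with $\gamma$ \emph{as small as we please}.

Let $U=u_h^E|_{y=0}$ and $P=p^E|_{y=0}$, where the subscript $h$ denotes horizontal components. The field $U$ solves
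\begin{equation}\label{W}
\p_t\cU+\cU\cdot\nabla_h\cU+\nabla_hP=0\qquad\text{on }\T^2 .
\end{equation}
A thin layer cannot change $P$, but it can replace $U$ by another solution of \eqref{W}. We choose a fast one, $Me+g$, where $M\gg1$, $e$ is a Diophantine direction and $g=O(1/M)$. We join it to $U$ by a path of solutions of \eqref{W}, and let the path parameter vary slowly with $\log y$. This gives an explicit solution of the inviscid Prandtl equations, which can be integrated along characteristics \cite{HH}. Its derivative $y\p_yu$ is arbitrarily small, although the total change of velocity is $M$. The existence of the path is the only reason for the restriction on $T$.

Tangential blowing is a classical means of preventing separation. A fast flushing flow was combined with analytic estimates in the control problem of \cite{CMSZ}. Here no control acts after the initial time.

\subsection{Uniform control of the Prandtl layer}

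Below the jet lies a viscous layer, which we want to keep close to the shear flow $M\operatorname{erf}(Y/2\sqrt{1+t})\,e$, where $Y=y/\sqrt\nu$. The difficulty is three-dimensional: a cross flow $z_2$ generates a streamwise velocity of size $M\p_2z_2$.

The Diophantine condition removes this factor $M$ at the cost of derivatives, which is enough to build an accurate approximate solution. To correct it to an exact solution, we measure the streamwise velocity with the weight $1/M$. The estimate closes because the approximate cross flow $q_2$ satisfies $\p_1q_2=O(1/(MY))$. We use the good unknown for monotone layers \cite{AWXY,MW}, in a Gaussian setting related to \cite{PZ}.

\subsection{Stability in the Navier--Stokes equations}

The remainder is estimated in conormal analytic norms, as in \cite{WWZ}, with a radius that depends on the solution, as in \cite{Che}. The plain energy estimate loses radius at the rate $M$, through a term containing only the vertical velocity $w_3$.

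As in Squire's reduction \cite{Sq}, $\Delta w_3$ obeys an essentially two-dimensional equation. We estimate it with the Rayleigh--Arnold weight of the concave profile \cite{Arn}; see \cite{GMM2} for a use of this weight in two-dimensional boundary layers. We cut the weight off both near the wall and far from it, and control the resulting error by the velocity energy. No boundary corrector or resolvent bound for the Orr--Sommerfeld equation is needed.

\section{Main Results}

Fix a unit vector $e\in\R^2$ whose slope is the golden ratio, so that
\begin{equation}\label{dioph}
|e\cdot\xi|\ge c/|\xi|\qquad\text{for }\xi\in\mathbb Z^2\setminus\{0\}.
\end{equation}
Horizontal components and the derivatives $\p_1,\p_2$ refer to the frame $(e,e^\perp)$. For a horizontal field $f$ depending on $x$ and a normal variable, $W[f]$ denotes the primitive of $-\dv_hf$ in that variable which vanishes on the wall. We put
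\[
\theta=M^{-1/25},\qquad\tau=1+t,\qquad V=\operatorname{erf}\Big(\frac Y{2\sqrt\tau}\Big),\qquad\varpi=e^{Y^2/4\tau}.
\]
The spaces $L^2_\varpi$ and $H^k_\varpi$ carry the weight $\varpi$ and involve only normal derivatives.

\subsection{Uniform control of the Prandtl layer (Theorem \ref{thmP})}

The Prandtl system with outer velocity $Me+g$ is
\begin{equation}\label{P}
\begin{gathered}
\p_tu^P+u^P\cdot\nabla_hu^P+W[u^P]\p_Yu^P-\p_Y^2u^P=\p_tg+M\p_1g+g\cdot\nabla_hg,\\
u^P|_{Y=0}=0,\qquad u^P|_{Y=\infty}=Me+g .
\end{gathered}
\end{equation}

\begin{theorem}\label{thmP}
Let $T,r,K>0$. Suppose that the real field $g(t,x)$ is holomorphic in $|\operatorname{Im}x|<r$ and satisfies $|\p_t^jg|\le K/M$ there, for $0\le t\le T$ and $j\le40$. If $M\ge M_0(T,r,K)$, then \eqref{P} has a solution $u^P=MVe+q$ on $[0,T]$ with
\begin{equation}\label{qbound}
\sup_{t\le T}\|e^{r|D|/8}\p_Yq\|^2_{L^2_xL^2_\varpi}+\int_0^Ta(t)^2dt\le C\theta^2,\qquad a(t):=\|e^{r|D|/8}\p_Yq\|_{L^2_xH^1_\varpi}.
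\end{equation}
The constant $C$ is independent of $M$.
\end{theorem}

The proof is in Section \ref{secP}.

\subsection{The inviscid limit on a time independent of the radius of analyticity (Theorem \ref{thmA})}

Our condition on the time is
\begin{equation}\label{time}
T\|\nabla_hU(0)\|_{L^\infty(\T^2)}+T^2\|\nabla_h^2P\|_{L^\infty([0,T]\times\T^2)}<1,
\end{equation}
with operator norms on matrices. It involves only traces on the wall. By local well-posedness in $H^3$, it holds for $T=c/\|u_{in}\|_{H^3}$.

We call an Euler flow \emph{analytic} if $\sup_{t\le T}\|\p^\beta u^E\|_{L^2(\Omega)}\le A^{|\beta|+1}|\beta|!$ for some $A$ and all $\beta\in\mathbb N^3$. By the equations, $\nabla p^E$ and all time derivatives of $u^E$ and $\nabla p^E$ are then analytic too, with a common radius.

\begin{theorem}\label{thmA}
Let $u^E$ be an analytic solution of \eqref{E} on $[0,T]$ satisfying \eqref{time}. There is a constant $C$ such that, for all small $\nu$, \eqref{NS} has a strong solution $u^\nu$ on $[0,T]$ with
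\[
\sup_{t\le T}\|u^\nu-u^E\|_{L^2(\Omega)}\le C\nu^{1/6},\qquad\|u^\nu\|_{L^4(0,T;L^\infty(\Omega))}\le C .
\]
\end{theorem}

The proof is in Sections \ref{secE} and \ref{secN}.

\subsection{Main Theorem}

\begin{theorem}[\textbf{Inviscid limit for Sobolev flows}]\label{mainNS}
Let $u^E\in C([0,T];H^3(\Omega))$ solve \eqref{E} and satisfy \eqref{time}. For all small $\nu$ there is a smooth solution $(u^\nu,p^\nu)$ of \eqref{NS} on $[0,T]$ such that
\begin{equation}\label{conv}
\sup_{t\le T}\|u^\nu-u^E\|_{L^2}^2+\nu\int_0^T\|\nabla u^\nu\|_{L^2}^2dt\to0\qquad\text{as }\nu\downarrow0 .
\end{equation}
Moreover, with an absolute constant $N_0$,
\begin{equation}\label{poly}
\sum_{j\le2}\ \sup_{t\le T}\big(\|\p_t^ju^\nu\|_{H^4}+\|\p_t^jp^\nu\|_{H^4}\big)\le\nu^{-N_0}.
\end{equation}
\end{theorem}

\begin{proof}
Choose $T'>T$ such that $u^E$ extends to $[0,T']$ and \eqref{time} holds there. Extend $u^E(0)$ to $\T^2\times\R$, mollify with the heat kernel, restrict to $\Omega$ and apply the Leray projector. This gives analytic data converging to $u^E(0)$ in $H^3$.

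By continuous dependence, the corresponding Euler flows $u^{E,n}$ exist on $[0,T']$ for large $n$ and converge in $C([0,T'];H^3)$. Their pressure Hessians converge in $C([0,T'];H^2)$, hence uniformly, so they satisfy \eqref{time}. They are analytic on $[0,T']$, since an analytic Euler flow remains analytic as long as it remains smooth \cite{BB,KV}. (The half space proof in \cite{KV} is unchanged for periodic horizontal variables.)

Let $u$ be the solution given by Theorem \ref{thmA} for $u^{E,n}$. By the energy identity, each interval of length $\nu^2$ contains a time at which $\|\nabla u\|_{L^2}^2\le C_n\nu^{-3}$. We also have
\[
\frac d{dt}\|\nabla u\|_{L^2}^2\le C\nu^{-1}\|u\|_{L^\infty}^2\|\nabla u\|_{L^2}^2,
\]
and the integral of $\nu^{-1}\|u\|^2_{L^\infty}$ over such an interval is at most $C_n$. Thus $\|u\|_{H^1}^2\le C_n\nu^{-3}$ for $t\ge\nu^2$.

In the standard smoothing estimates for strong solutions, each further derivative costs a fixed power of $1/\nu$ and of this bound. Hence \eqref{poly} holds on $[2\nu^2,T']$ once $\nu$ is small depending on $n$. Here the pressure is normalized so that its horizontal mean is that of $-u_3^2$.

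Set $u^\nu(t)=u(t+2\nu^2)$, and let $n=n(\nu)\to\infty$ slowly enough. Then $u^\nu\to u^E$ in $C([0,T];L^2)$. The energy identities for $u^\nu$ and $u^E$ give the rest of \eqref{conv}.
\end{proof}

The kinetic step is the following form of \cite[Theorem 2]{JK}. Let $\mathfrak P\ge1/2$, and let $(u,p)$ solve \eqref{NS} on $[0,T]$ with $\nu=\eta_0\kappa$. Assume that the left side of \eqref{poly} is at most $\kappa^{1/2-\mathfrak P}$; this implies the hypotheses on the fluid made there. Let
\begin{equation}\label{scale}
\sqrt\e=\exp(-\mathfrak CT\kappa^{-\mathfrak P}),
\end{equation}
with $\mathfrak C$ large. Let $f_2$ be the second order correction of \cite{JK}, which is determined by $(u,p)$ and obeys $|f_2|\le C(|p|+\kappa|\nabla u|)e^{-|v-\e u|^2/8}$. Call an initial remainder $f_{R,in}$ \emph{admissible} if it satisfies the uniform bounds on the data required in that theorem. For each admissible $f_{R,in}$, the problem \eqref{B}--\eqref{diffuse} has a unique solution on $[0,T]$ of the form
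\begin{equation}\label{JKform}
F=\cM_{\e u}+(\e^2f_2+\e^{3/2}f_R)\sqrt{\cM_{\e u}},\qquad f_R(0)=f_{R,in},\qquad\sup_{t\le T}\|f_R\|_{L^2}\le C\e^{-1/4}.
\end{equation}

\begin{theorem}[\textbf{Hydrodynamic limit toward Sobolev Euler flows}]\label{mainB}
Let $u^E$ and $u^\nu$ be as in Theorem \ref{mainNS}, with $\nu=\eta_0\kappa$. Impose \eqref{scale} with $\mathfrak P=N_0+1$. For small $\kappa$ and admissible initial remainders, the solution \eqref{JKform} built on $u^\nu$ exists on $[0,T]$, and
\[
\sup_{t\le T}\bigg\|\frac{F-\cM_{\e u^E}}{\e\,\cM_0^{1/4}}\bigg\|_{L^2(\Omega\times\R^3)}\to0\qquad\text{as }\e\downarrow0 .
\]
\end{theorem}

\begin{proof}
By \eqref{poly} the quoted theorem applies, and $\e\|u^\nu\|_{L^\infty}\to0$. Therefore
\[
\sqrt{\cM_{\e u^\nu}}\le C\cM_0^{1/4},\qquad|\cM_{\e u^\nu}-\cM_{\e u^E}|\le C\e|u^\nu-u^E|\cM_0^{1/2}.
\]
By \eqref{JKform}, the norm in question is at most $C\e^{1/4}+C\|u^\nu-u^E\|_{L^2}$.
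\end{proof}

\section{Boundary layer expansion and Source terms}\label{secE}

In this section $u^E$ is as in Theorem \ref{thmA}. The constants $r$ and $K$ depend only on $u^E$ and $T$. We decrease $r$ and increase $K$ finitely many times.

\subsection{A path of flows on the wall}

\begin{lemma}\label{path}
For large $M$ there are solutions $\cU(t,x,s)$ of \eqref{W} on $[0,T]$, real for real arguments and holomorphic for $|\operatorname{Im}x|<r$ and $\operatorname{dist}(s,[0,1])<r/M$, such that
\[
\cU|_{s=0}=U,\qquad\cU|_{s=1}=Me+g,\qquad|\nabla_h\cU|\le K,\qquad|\p_t^jg|\le K/M\quad(j\le40).
\]
The solution of $\p_t\rho+\dv_h(\rho\,\cU)=0$, $\rho(0)=1$, is holomorphic on the same set, with $K^{-1}\le|\rho|\le K$ and $|\arg\rho|\le1/10$.
\end{lemma}

\begin{proof}
Let $\Pi$ subtract the mean over $\T^2$. By \eqref{dioph} we can define analytic functions
\[
\gamma_1=-\p_1^{-1}\Pi P,\qquad\gamma_{n+1}=-\p_1^{-1}\Pi\Big(\p_t\gamma_n+\frac12\sum_{i+j=n}\nabla_h\gamma_i\cdot\nabla_h\gamma_j\Big).
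\]
Put $g^\sharp=\sum_{n\le50}M^{-n}\nabla_h\gamma_n$. Then $Me+g^\sharp$ solves \eqref{W} up to an error $O(M^{-50})$, and the same holds for the time derivatives of this error. Consider the characteristics
\[
\ddot X=-\nabla_hP(t,X),\qquad X(0)=x_0,\qquad\dot X(0)=(1-s)U(0,x_0)+s\big(Me+g^\sharp(0,x_0)\big).
\]
Since $|\operatorname{Im}\ddot X|\le K|\operatorname{Im}X|$, we have $|\operatorname{Im}X|\le K(|\operatorname{Im}x_0|+M|\operatorname{Im}s|)$ as long as the right side is small.

The Jacobian $J=D_{x_0}X$ satisfies $\ddot J=-\nabla_h^2P\,J$, $J(0)=I$ and $\dot J(0)=(1-s)\nabla_hU(0)+O(1/M)$. Call the two terms in \eqref{time} $A$ and $B$. Up to an error which vanishes as $r\to0$ and $M\to\infty$,
\[
\sup|J-I|\le\frac{A+B/2}{1-B/2}<1 .
\]
So $X-x_0$ is a contraction in $x_0$, and $x_0\mapsto X$ has a holomorphic inverse on a strip independent of $M$. Set $\cU(t,X,s)=\dot X$ and $\rho(t,X,s)=1/\det J$. Then $\nabla_h\cU=\dot JJ^{-1}$ is bounded. The bound on $\arg\rho$ follows from Cauchy's estimates in $(x,Ms)$, after decreasing $r$.

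Finally, along the characteristics with $s=1$, the difference $g-g^\sharp$ solves a linear equation with bounded coefficients, zero data and source $O(M^{-50})$. By this equation and Cauchy's estimates, $\p_t^j(g-g^\sharp)=O(M^{j-50})$ in a smaller strip.
\end{proof}

\subsection{The inviscid layer}

\begin{lemma}\label{flank}
For $\Lambda\ge\Lambda_0(M)$ and $\delta>0$ there is a solution of
\begin{equation}\label{IP}
\p_tu^F+u^F\cdot\nabla_hu^F+W[u^F]\p_yu^F+\nabla_hP=0
\end{equation}
on $[0,T]$, holomorphic for $|\operatorname{Im}x|<r$ and $|\arg y|<r$, which satisfies there
\begin{equation}\label{Fbounds}
\begin{gathered}
|\nabla_hu^F|\le K,\qquad|y\p_yu^F|\le\frac{C_M}{\log\Lambda},\\
|u^F-U|\le C_{M,\Lambda}(1+|y|/\delta)^{-2},\qquad|u^F-Me-g|\le C_{M,\Lambda}|y/\delta|^2 .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
On the sector $|\arg\eta|<1/2$ define
\[
S(\eta)=\frac{\log(\Lambda^2+\eta^2)-\log(1+\eta^2)}{2\log\Lambda}.
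\]
Then $\operatorname{dist}(S,[0,1])+|\eta S'|\le C/\log\Lambda$. Also $S=1+O(\eta^2)$ near $0$, and $S=O(\Lambda^2\eta^{-2})$ at infinity. Let
\[
H(t,x,\eta)=\int_0^\eta\rho(t,x,S(\eta'))\,d\eta' .
\]
Since $|\arg\p_\eta H|\le1/10$, the map $\eta\mapsto H$ is injective on the sector, $|H|$ is comparable to $|\eta|$, and the image contains $\{|\arg H|<1/4\}$. Define $\eta(t,x,y)$ by $\delta H=y$, and put $u^F=\cU(t,x,S(\eta))$.

Integrating the continuity equation in $\eta$ gives $W[u^F]=\delta(\p_tH+u^F\cdot\nabla_hH)$. Thus $\eta$ is transported by $(u^F,W[u^F])$, and \eqref{IP} follows from \eqref{W}. By Cauchy's estimates, $|\nabla_h\eta|+|y\p_y\eta|\le K|\eta|$ on a smaller set. Since $|\p_s\cU|\le C_M$, the chain rule gives \eqref{Fbounds}.
\end{proof}

\subsection{The approximate solution}

Set
\[
\ell=\sqrt\nu,\qquad\delta=\ell^{2/3},\qquad Y=y/\ell,\qquad L=8\sqrt{(1+T)\log(1/\ell)},\qquad y_1=L\ell .
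\]
Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. With $u^P$ from Theorem \ref{thmP} and $g$ from Lemma \ref{path}, define
\[
f^F=u^F-U,\qquad f^P=\chi(Y/L)(u^P-Me-g),\qquad f^c=-ye^{-y}\int_0^\infty(f^F+f^P)\,dy',
\]
and
\begin{equation}\label{defb}
f=f^F+f^P+f^c,\qquad b=u^E+(f,W[f]).
\end{equation}
The field $b$ is divergence free and vanishes on the wall. The corrector $f^c$ makes $W[f]$ decay at infinity.

We use conormal derivatives that vanish in the viscous layer. Let
\[
\varphi_0(y)=\frac y{1+y},\qquad\varphi(y)=\frac1{10}\varphi_0\big((y-y_1)_+\big),\qquad f_\beta=\frac{\sigma^{|\beta|}}{|\beta|!}\varphi^{\beta_3}\p^\beta f,
\]
where $\beta\in\mathbb N^3$ and $\sigma>0$. With $\la\beta\ra=1+|\beta|$, put
\[
\|f\|_k^2=\sum_\beta\la\beta\ra^{2k}\|f_\beta\|_{L^2(\Omega)}^2,\qquad[f]_k=\sum_\beta\la\beta\ra^k\|f_\beta\|_{L^\infty(\Omega)},\qquad[f]=[f]_{12}.
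\]
The norm $\|f\|_{k,h}$ contains only the terms with $\beta_3=0$, and $[f]'$ only those with $\beta\ne0$. A weight written inside a norm is not differentiated. For example, $\|\varphi_0f\|_k$ is built from $\varphi_0f_\beta$. We shall use
\begin{equation}\label{leib}
\begin{gathered}
|(f\tilde f)_\beta|\le\sum_{\beta'+\beta''=\beta}|f_{\beta'}||\tilde f_{\beta''}|,\\
(\p_jf)_\beta=\frac{\la\beta\ra}\sigma f_{\beta+e_j}\quad(j=1,2),\qquad\varphi(\p_yf)_\beta=\frac{\la\beta\ra}\sigma f_{\beta+e_3}.
\end{gathered}
\end{equation}

\begin{proposition}\label{propb}
There are $\sigma_0\le2^{-10}$ and $K$, depending only on $u^E$ and $T$, with the following properties. Let $\sigma\le\sigma_0$, let $M$ be large, then $\Lambda$ large, and then $\nu$ small. Let $C_*$ denote constants independent of $\nu$.

\textup{(i)} We have $\sup_t\|b-u^E\|_{L^2}\le C_*\ell^{1/3}$ and $\|b\|_{L^\infty}\le C_*$. The source term $F^b=\p_tb+b\cdot\nabla b+\nabla p^E-\nu\Delta b$ satisfies
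\begin{equation}\label{source}
\int_0^T\big(\|F^b\|_{10}^2+\|\varphi_0\curl F^b\|_{10}^2\big)dt\le C_*\ell^{4/3}.
\end{equation}

\textup{(ii)} We have $[\nabla_hb_h]+[\varphi_0^{-1}b_3]\le K$ and $[b_h]'+[\varphi_0^{-1}b_3]'\le K\sigma$. If the suprema are restricted to $y\le2y_1$, then $[y^{-1}b_3]\le K\theta$.

\textup{(iii)} We have
\[
\p_yb_h=\ell^{-1}\chi(Y/L)(MV_Ye+q_Y)+b'+b'',
\]
where $[b']+[\p_yb']\le K$, $[\varphi_0b'']\le\theta$ and $[\varphi_0^2\p_yb'']\le1+a$. On each fixed compact subset of $\{Y>0\}$, the difference $\p_Y^2b_h-MV_{YY}e-q_{YY}$ tends to zero with $\nu$ in the norm $[\,\cdot\,]$.

The bounds in \textup{(ii)} and \textup{(iii)} also hold after one or two horizontal derivatives.
\end{proposition}

\begin{proof}
All terms are holomorphic in $x$ in a fixed strip. For $y\ge y_1$ we have $f^P=0$, and $W[f^P]$ is independent of $y$. Hence the restriction of each term to $y\ge y_1$ extends holomorphically to $|\operatorname{Im}y|<r\min(\operatorname{Re}y,1)$. By Cauchy's estimates it suffices to bound the terms themselves on these sets.

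By Lemma \ref{gauss} in the Appendix and \eqref{qbound},
\[
|q|\le K\theta,\qquad|q-g|\le K\theta\varpi^{-1/2},\qquad|q_Y|\le Ka\varpi^{-1/2}.
\]
Also $\varpi^{-1/2}\le\ell^2$ for $Y\ge L/2$.

Parts (ii) and (iii) now follow from \eqref{Fbounds}. We take $b'=\p_y(u_h^E+f^c)$, and $b''$ consists of $\p_yu^F$ and the derivative of the cutoff. For the last bound in (ii), note that $b_h=Me+g+f^P+o(1)$ on $y\le2y_1$, so that $\dv_hb_h=O(\theta)$ there.

For (i), we allow constants to depend on $M$ and $\Lambda$. In $L^2(\Omega)$, the terms $f^F$ and $f^P$ have sizes $\delta^{1/2}$ and $\ell^{1/2}$. The terms $f^c$ and $W[f]$ are $O(\delta)$ in $L^2\cap L^\infty$. This gives the first assertion.

Next subtract from $F^b_h$ the Euler equation, the equation for $f^F$ obtained from \eqref{IP} and \eqref{W}, and the equation for $f^P$ obtained from \eqref{P}. Put
\[
\varrho=u^E_h-U=O(y),\qquad\tilde\varrho=u_h^E+f^F-Me-g=O(y+y^2/\delta^2).
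\]
The remaining terms, and their sizes in $L^2((0,T)\times\Omega)$, are as follows:
\[
\begin{array}{ll}
\varrho\cdot\nabla_hf^F+f^F\cdot\nabla_h\varrho+W[\varrho]\p_yf^F&\quad\delta^{3/2},\\[2pt]
\tilde\varrho\cdot\nabla_hf^P+f^P\cdot\nabla_h\tilde\varrho+W[\tilde\varrho]\p_yf^P&\quad\ell^{1/2}(\ell/\delta)^2,\\[2pt]
W[f^P]\p_yf^F&\quad\ell\delta^{-1/2},\\[2pt]
W[f]\p_yu_h^E\text{ and the transport terms containing }f^c\text{ or }W[f^c]&\quad\delta,\\[2pt]
\nu\Delta(u_h^E+f^F+f^c)+\nu\Delta_hf^P&\quad\ell^2\delta^{-3/2},\\[2pt]
\text{commutators with }\chi(Y/L)&\quad\ell .
\end{array}
\]
Each is $O(\ell^{2/3})$. The same holds after applying $\varphi_0\p_y$, since the terms involve at most one normal derivative of $q$. The vertical component is
\[
F_3^b=(\p_t+b\cdot\nabla)W[f]+f\cdot\nabla_hu_3^E+W[f]\p_yu_3^E-\nu\Delta b_3 .
\]
It is $O(\delta)$, because $|b_3|+|u^E_3|\le K\varphi_0$. The time derivatives of $f^F$ and $f^P$ are bounded by their equations. Only horizontal derivatives of $F^b_3$ enter the curl, so \eqref{source} follows.
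\end{proof}

\section{A priori estimates for the Prandtl layer}\label{secP}

We prove Theorem \ref{thmP}. In this section $\nabla$ and $\dv$ are horizontal, and constants do not depend on $M$. We use the variable $Z=Y/\sqrt\tau$, in which $V=\operatorname{erf}(Z/2)$ and $\varpi=e^{Z^2/4}$ are independent of time. A prime denotes $\p_Z$. Norms and inner products in $Z$ carry the weight $\varpi$. Let
\[
\cG=\p_Z+\frac Z2,\qquad\cA=-\cG\p_Z=-\p_Z\cG+\frac12 .
\]
Then $\cG V'=0$, and $\cG$ is the formal adjoint of $-\p_Z$. We use Lemma \ref{gauss} freely. With
\[
\cL q=\tau^{-1}\cA q+MV\p_1q+MV'W[q]e,\qquad Q(q,z)=q\cdot\nabla z+W[q]z',
\]
the system \eqref{P} becomes
\[
\cR(q):=\p_tq+\cL q+Q(q,q)-(\p_tg+M\p_1g+g\cdot\nabla g)=0,\qquad q|_{Z=0}=0,\quad q|_{Z=\infty}=g .
\]

\subsection{The quasi-steady problem}

\begin{lemma}\label{steady}
For each Fourier mode $\xi\ne0$ and each $F\in L^2_\varpi$, the equation $\cL z=F$ has a solution $z\in H^2_\varpi$ with $z(0)=0$. It depends linearly on $F$, and
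\begin{equation}\label{res}
\|z\|_{H^2}+M^{1/3}\|z\|_{H^1}+M^{0.49}\big(\|\dv z\|+\|Vz_2'\|\big)+M\|V\p_1z_2\|\le C|\xi|^C\|F\| .
\end{equation}
\end{lemma}

\begin{proof}
Let $k=M\xi_1$, so that $1/|k|\le C|\xi|/M$. We assume $|k|\ge1$. Otherwise $M\le C|\xi|$, and the real parts of the identities below suffice.

The second component solves $\tau^{-1}\cA z_2+ikVz_2=F_2$, which is solvable by the Lax--Milgram lemma. Testing with $z_2$ gives
\[
\|z_2'\|^2+|k|\|V^{1/2}z_2\|^2\le C\|F\|\|z_2\| .
\]
By \eqref{interp} with $\lambda=|k|^{-1/3}$, we get $|k|^{2/3}\|z_2\|+|k|^{1/3}\|z_2'\|\le C\|F\|$. The imaginary part of the test with $Vz_2$ gives
\[
|k|\|Vz_2\|^2\le\|F\|\|Vz_2\|+C\|z_2'\|\|z_2\| .
\]
So $|k|\|Vz_2\|\le C\|F\|$, and then $\|z_2\|_{H^2}\le C\|F\|$ by the equation. The real part of the test with $V^2z_2$ gives $\|Vz_2'\|\le C|k|^{-1/2}\|F\|$.

The divergence $d$ must solve
\[
\tau^{-1}\cA d+ikVd-ikV'\int_0^Zd=\dv F,\qquad d(0)=0 .
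\]
Since $\cG(Vd-V'\int_0^Zd)=V\cG d$, testing this equation with $-f'$ shows that it is equivalent to the following problem for $G=\cG d$:
\[
\tau^{-1}\Big(\la G',f'\ra+\frac12\la G,f\ra\Big)+ik\la VG,f\ra=-\la\dv F,f'\ra\qquad\text{for all }f\in H^1_\varpi .
\]
This is solvable by the Lax--Milgram lemma. Taking $f=G$ and using \eqref{interp} gives
\[
\|G\|_{H^1}+|k|^{1/2}\|V^{1/2}G\|+|k|^{1/3}\|G\|\le C\|\dv F\| .
\]
This bounds $d$ in $H^2$ and in $H^1$. Moreover, by the Cauchy--Schwarz and H\"older inequalities,
\[
\|d\|\le C\|G\|_{L^1(0,1)}+C\|V^{1/2}G\|\le C\|V^{1/2}G\|^{0.98}\|G\|^{0.02}\le C|k|^{-0.49}\|\dv F\| .
\]
Finally set $z_1=(d-i\xi_2z_2)/(i\xi_1)$. This solves the first component of the equation, and by \eqref{dioph} the division costs only a power of $|\xi|$.
\end{proof}

\subsection{An approximate solution}

For a norm $\mathcal N$ in $Z$, write $f=O_{\mathcal N}(\lambda)$ if
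\[
\sum_\xi e^{r|\xi|/2}\la\xi\ra^n\sup_t\mathcal N(\p_t^jf_\xi)\le C_n\lambda\qquad\text{for all }n\text{ and all }j\le j_* .
\]
We start with $j_*=39$ and lower it by two at each of the fifteen steps below. Lemma \ref{steady} holds in these classes, because the commutator of $\p_t$ with $\cL$ is $-\tau^{-2}\cA$.

\begin{lemma}\label{approx}
There is a field $q^a$ with $q^a|_{Z=0}=0$ and $\cR(q^a)=O_{L^2}(M^{-5})$ such that, with $d^a=\dv q^a$,
\begin{gather}
q^a-g=O_{H^2}(\theta),\qquad d^a-\dv g=O_{L^2}(\theta M^{-1/2}),\qquad V(q_2^a)'=O_{L^2}(\theta M^{-1/2}),\label{a1}\\
MV\p_1q_2^a=O_{L^\infty}(1)+O_{L^2}(\theta).\label{a2}
\end{gather}
Here the $L^\infty$ norm is unweighted.
\end{lemma}

\begin{proof}
Let $\chi_0=1-\chi(M^{1/10}Z)$ and $I=\int_0^Z\chi_0/V^2$. Define
\[
q^{(0)}=\frac{\chi_0}V\,g+V'I\,(\p_1^{-1}\dv g)\,e .
\]
Then $q^{(0)}-g=O_{H^2}(M^{-7/10})$, and $W[q^{(0)}]=-VI\dv g$. Hence
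\[
MV\p_1q^{(0)}+MV'W[q^{(0)}]e=\chi_0M\p_1g .
\]
It follows that
\[
\cR(q^{(0)})=-(1-\chi_0)M\p_1g+O_{L^2}(M^{-7/10})=O_{L^2}(M^{-1/20}),
\]
and that the mean of $\cR(q^{(0)})$ over $\T^2$ is $O_{L^2}(M^{-7/10})$.

Given $q^{(n)}$, define $z^{(n)}$ as follows. Its nonzero modes $z^{(n)}_{\ne}$ solve $\cL z=\cR(q^{(n)})$ by Lemma \ref{steady}. Its mean solves the Dirichlet problem for $\p_t+\tau^{-1}\cA$, with the mean of $\cR(q^{(n)})$ as source. For the latter, we extend the source to negative times and solve from $t=-1/2$, near which the extension vanishes. The solution is then bounded in $H^2_\varpi$ by the source and one of its time derivatives, and likewise for higher time derivatives. For $q^{(n+1)}=q^{(n)}-z^{(n)}$ we have
\[
\cR(q^{(n+1)})=-\p_tz^{(n)}_{\ne}-Q(q^{(n)},z^{(n)})-Q(z^{(n)},q^{(n+1)}).
\]
Up to horizontal derivatives, which our classes absorb,
\[
\|Q(q,z)\|\le C\|q'\|\|z\|_{H^2},\qquad\|Q(z,q)\|\le C\|q'\|\|z\|_{H^1},
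\]
whenever $q$ vanishes at $Z=0$ and $z$ decays at infinity.

Induction now shows that $(q^{(n)})'=O_{L^2}(M^{-1/3})$, that $\cR(q^{(n)})=O_{L^2}(M^{-1/20-n/3})$, and that the mean of $\cR(q^{(n)})$ is $O_{L^2}(M^{-7/10})$. The last claim follows from the second one when $n\ge2$. When $n=1$, the mean comes only from the quadratic terms, and these are
\[
O(M^{-7/10})\,O(M^{-1/20})+O(M^{-1/3-1/20})^2 .
\]
Take $q^a=q^{(15)}$. Since $\theta M^{-1/2}=M^{-0.49-1/20}$, the bounds \eqref{a1} and \eqref{a2} follow from \eqref{res} and the formula for $q^{(0)}$.
\end{proof}

\subsection{Proof of Theorem \ref{thmP}}

We seek $q=q^a+z$, where $z$ vanishes at $t=0$, at $Z=0$ and at infinity. With $d=\dv z$,
\begin{equation}\label{zeq}
\p_tz+\cL z=-H-Q(z,z)-\cR(q^a),\qquad H=Q(q^a,z)+Q(z,q^a).
\end{equation}
In this subsection only, let $\|f\|_k^2=\sum_\xi e^{2\sigma(t)|\xi|}\la\xi\ra^{2k}\|f_\xi\|^2$, where $\la\xi\ra=1+|\xi|$, $\sigma(0)=r/4$ and $\dot\sigma=-\lambda(t)$. Let $J=(M^{1/2}+\la D\ra)^{-1}$. For a small constant $c_0$, define
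\begin{align*}
\cE&=\|J\cG d\|_3^2+\|z_2\|_3^2+c_0^2M^{-2}\|\cG z\|_3^2,\\
\cD&=\|J(\cG d)'\|_3^2+\|z_2'\|_3^2+c_0^2M^{-2}\|(\cG z)'\|_3^2 .
\end{align*}
Let $\cE_+$ be $\cE$ with the index $3$ replaced by $7/2$. The weights $\la\xi\ra^k/(M^{1/2}+\la\xi\ra)$ change by at most a power of $\la\xi-\xi'\ra$ between two frequencies, uniformly in $M$. So multiplication by the coefficients in Lemma \ref{approx} is bounded in all these norms.

We test the second component of \eqref{zeq} with $z_2$, the full equation with $-(\cG z)'$, and its divergence with $-(\cG d)'$. A term $f$ that vanishes at $Z=0$ may equivalently be paired as $\la\cG f,\cG z\ra$ or $\la\cG f,\cG d\ra$.

\smallskip
\textbf{Step 1: The shear terms.} The operator $MV\p_1$ is skew-symmetric, and
\begin{align*}
\cG\big(MV\p_1d+MV'\p_1W[z]\big)&=MV\p_1\cG d,\\
\cG\big(MV\p_1z+MV'W[z]e\big)&=MV\p_1\cG z+MV'(-\p_2z_2,\ \p_1z_2).
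\end{align*}
Only the last term contributes. Its contribution is at most $Cc_0\cE_+$.

\smallskip
\textbf{Step 2: The term $H$ in the estimate of $\cG z$.} By \eqref{a1}, the terms $q^a\cdot\nabla z$, $z\cdot\nabla q^a$ and $W[z](q^a)'$ satisfy $\|\cG(\cdot)\|_{5/2}\le C\theta\|\cG z\|_{7/2}$. The term $W[q^a]z'$ is bounded in $L^2_\varpi$ by $C\theta\|Zz'\|\le C\theta\|z\|_{H^2}$. The total contribution is at most $C\theta(\cE_++\cD)$.

\smallskip
\textbf{Step 3: The term $H$ in the estimate of $z_2$.} The terms $q^a\cdot\nabla z_2$, $W[q^a]z_2'$ and $z_2\p_2q_2^a$ contribute at most $C\theta(\cE_++\cD)$. By \eqref{a2} and Hardy's inequality,
\begin{equation}\label{streak}
\|z_1\p_1q_2^a\|_3\le\frac CM\big(\|z'\|_3+\theta\|z''\|_3\big)\le\frac C{c_0}\big(\cE^{1/2}+\theta\cD^{1/2}\big).
\end{equation}
Since $|W[z]|\le CV\|\cG d\|$, the last bound in \eqref{a1} gives
\[
\|W[z](q_2^a)'\|_{5/2}\le C\theta M^{-1/2}\|\cG d\|_{5/2}\le C\theta\|J\cG d\|_{7/2}.
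\]

\smallskip
\textbf{Step 4: The term $H$ in the estimate of $\cG d$.} We have
\begin{align*}
\dv H={}&q^a\cdot\nabla d+W[q^a]d'+W[z](d^a)'+\nabla W[z]\cdot(q^a)'\\
&+2\p_iq_j^a\p_jz_i+z\cdot\nabla d^a+\nabla W[q^a]\cdot z' .
\end{align*}
The first line involves $z$ only through $d$, and is treated as in Step 2. The second line is paired with $(\cG d)'$, so we bound $\|J(\cdot)\|_3$.

The terms containing $z_2$ or $\nabla z_2$ are at most $C\theta\cE^{1/2}$. So is $\p_1q_1^a\,\p_1z_1$, because $\p_1z_1=d-\p_2z_2$. The term $\p_1q_2^a\,\p_2z_1$ obeys the bound \eqref{streak}, because $J\p_2$ is bounded.

For the rest we use $J\le M^{-1/2}$, the second bound in \eqref{a1}, and its consequence $|\nabla W[q^a]|\le C\theta M^{-1/2}(1+Z)$. They give
\[
\|J(z_1\p_1d^a)\|_3+\|J(\nabla W[q^a]\cdot z')\|_3\le\frac{C\theta}M\|z''\|_3\le\frac{C\theta}{c_0}\cD^{1/2}.
\]

\smallskip
\textbf{Step 5: Conclusion.} The algebra property in $x$ gives
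\[
\|\cG Q(z,z)\|_{5/2}\le C\|z'\|_{7/2}\|z''\|_3\le Cc_0^{-2}M^2\cE_+^{1/2}\cD^{1/2}.
\]
This controls the quadratic term in all three estimates. Collecting the terms, for $M$ large depending on $c_0$,
\[
\frac12\frac{d\cE}{dt}+\lambda(\cE_+-\cE)+c\cD\le C\big(c_0+\theta+c_0^{-2}M^2\cD^{1/2}\big)\cE_++Cc_0^{-2}\cE+CM^{-10}.
\]
Take $\lambda$ equal to the coefficient of $\cE_+$ on the right, and fix $c_0$ with $Cc_0T\le r/32$. As long as $\sigma\ge r/8$, Gronwall's inequality gives
\[
\sup\cE+\int\cD\,dt\le CM^{-10}.
\]
Then $\int\lambda\,dt\le r/16$ for large $M$, so the bound persists on $[0,T]$. These estimates are uniform for the Galerkin approximations $|\xi|\le n$, which are semilinear parabolic systems in $Z$. Letting $n\to\infty$ gives a solution $z$. Together with \eqref{a1}, this proves \eqref{qbound}. \qed

\section{Navier--Stokes approximations of the Euler equations}\label{secN}

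We prove Theorem \ref{thmA}, using the norms of Section \ref{secE}. Let $u^\nu$ be the strong solution with $u^\nu(0)=b(0)$. Put $w=u^\nu-b$, $\omega=\curl w$ and $\Gamma=\curl b$. Then $w$ vanishes initially and on the wall, and
\begin{gather}
\p_tw+b\cdot\nabla w+w\cdot\nabla b+w\cdot\nabla w+\nabla\pi-\nu\Delta w=-F^b,\label{weq}\\
\p_t\omega+b\cdot\nabla\omega-\nu\Delta\omega=S+N-\curl F^b,\label{oeq}
\end{gather}
where
\[
S=\omega\cdot\nabla b+\Gamma\cdot\nabla w-w\cdot\nabla\Gamma,\qquad N=\omega\cdot\nabla w-w\cdot\nabla\omega .
\]
For a large parameter $R$, define
\[
\chi_R(Y)=\chi(Y/2R)^2\big(1-\chi(RY/2)\big)^2,\qquad m=-V_{YY}>0,\qquad\psi=(\chi_R/m)^{1/2}.
\]
Thus $\chi_R=1$ on $[2/R,R]$, and $\psi$ is smooth and supported in $[1/R,2R]$. The function $m$ is comparable to $Y/\varpi$. Let
\[
\phi=w_3/\ell,\qquad\zeta=\ell\Delta w_3=\ell(\p_2\omega_1-\p_1\omega_2).
\]
Our energy and dissipation are
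\begin{align*}
\cE&=\|w\|_{10,h}^2+M^{-4}\|\varphi_0\omega\|_{10}^2+M^4\|\psi\zeta\|_{9,h}^2,\\
\cD&=\nu\|\nabla w\|_{10,h}^2+M^{-4}\nu\|\varphi_0\nabla\omega\|_{10}^2 .
\end{align*}
Let $\cE_+$ be $\cE$ with each index raised by $1/2$, and put $X=(\cE+\cD)^{1/2}$. The radius solves $\dot\sigma=-\lambda(t)\sigma$, $\sigma(0)=\sigma_0$. Its variation produces the term $\lambda(\cE_+-\cE)$ on the left side of the energy inequality.

We distinguish three kinds of constants.
\begin{itemize}
\item $K$ and $K_1$ depend only on $u^E$ and $T$.
\item $C$ may also depend on the lower bound $\sigma\ge\sigma_*:=\sigma_0e^{-K_1T-1}$, which we assume for now.
\item $C_*$ may also depend on $M$, $\Lambda$ and $R$, but not on $\nu$.
\end{itemize}

\subsection{Elliptic estimates and Nonlinear estimates}

\begin{lemma}\label{elliptic}
For $1\le k\le11$,
\begin{gather}
\|w\|_k\le C\|w\|_{k,h}+C\|\varphi_0\omega\|_{k-1},\qquad\|\varphi_0\p_yw\|_k\le C\|\varphi_0\omega\|_k+C\|w\|_{k+1},\label{e1}\\
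\sum_\beta\la\beta\ra^{2k}\Big(\|\varphi_0^{-1}(w_3)_\beta\|_{L^2}^2+\|\varphi_0^{-1/2}(w_3)_\beta\|_{L^\infty_yL^2_x}^2\Big)\le C\|w\|_{k+1}^2 .\label{e2}
\end{gather}
The bound \eqref{e2} also holds with $\beta_3=0$ on both sides. Moreover,
\begin{equation}\label{nonlin}
\|w\cdot\nabla w\|_{19/2,h}+\|\varphi_0N\|_{19/2}\le C_*\ell^{-1/2}L\,X\,\cE_+^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
We express $\p_yw$ through $\omega$ and $\nabla_hw$. For $\beta_3\ge1$ this gives
\[
|w_\beta|\le\frac\sigma{|\beta|}\varphi|\omega_{\beta-e_3}|+2\varphi\sum_{j=1,2}|w_{\beta-e_3+e_j}| .
\]
Since $\varphi\le1/10$, the last sum is absorbed at each order $|\beta|$. This proves \eqref{e1}. Next,
\begin{equation}\label{dy}
\p_y(f_\beta)=(\p_yf)_\beta+\sigma\frac{\beta_3}{|\beta|}\varphi'(\p_yf)_{\beta-e_3}.
\end{equation}
For $f=w_3$ we have $\p_yf=-\dv_hw_h$, and $f_\beta$ vanishes on the wall. So \eqref{e2} follows from Hardy's inequality and the Sobolev inequality in $y$.

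The terms with $\beta_3\ge1$ are supported where $\varphi_0\ge\ell$. Hence $\ell\|\omega\|_{10}+\ell\|\p_yw\|_9\le C_*X$. By \eqref{dy} and $\|f\|_{L^\infty_y}^2\le2\|f\|_{L^2_y}\|\p_yf\|_{L^2_y}$, we obtain
\[
[w]_1+[\varphi_0\omega]_1+[\varphi_0\p_yw]_0\le C_*\ell^{-1/2}X .
\]
In \eqref{leib} we use $\la\beta\ra^k\le C(\la\beta'\ra^k+\la\beta''\ra^k)$, and put the factor without the weight in $L^\infty$. This proves \eqref{nonlin} for the terms $w_h\cdot\nabla_hw$, $w_h\cdot\nabla_h\omega$, $\omega_h\cdot\nabla_hw$ and $\omega_3\p_yw$. For the last one, recall that $\omega_3=\p_1w_2-\p_2w_1$.

For $w_3\p_yw$ and $w_3\p_y\omega$, use the $L^\infty_y$ bound in \eqref{e2} together with $\varphi_0^{1/2}\le C\ell^{-1/2}(\varphi+L\ell)$. The operator $\varphi\p_y$ costs one index by \eqref{leib}, and $\ell\p_y$ is controlled by $\cD^{1/2}$. The factor without the weight is now placed in $L^\infty_x$.
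\end{proof}

\subsection{Green's function and the concave profile}

Fix a Fourier mode $\xi\ne0$ and put $\alpha=\ell|\xi|$. Then $\zeta=\phi_{YY}-\alpha^2\phi$ and $\phi(0)=0$. So $\phi=-\int G(Y,Y')\zeta(Y')\,dY'$, where
\[
G(Y,Y')=\frac{e^{-\alpha|Y-Y'|}-e^{-\alpha(Y+Y')}}{2\alpha}.
\]
Write $\phi=\phi^{(1)}+\phi^{(2)}$, where the two parts are generated by $\chi_R\zeta$ and $(1-\chi_R)\zeta$. For $\xi=0$ we have $\phi=\zeta=0$.

\begin{lemma}\label{split}
With norms in $L^2(dY)$, and $C$ independent of $\alpha$ and $R$,
\[
|\phi^{(1)}|\le C\min(Y,1)\|\psi\zeta\|,\qquad|\phi^{(2)}|\le CR^{-1/2}(1+Y)|\xi|\|w\| .
\]
Moreover, $\int\phi^{(1)}\chi_R\bar\zeta\,dY$ is real.
\end{lemma}

\begin{proof}
The first bound follows from $0\le G\le\min(Y,Y')$ and $\int(1+Y')^2m\,dY'\le C$. The last assertion holds because $G$ is real and symmetric.

Let $\tilde G=(1-\chi_R(Y'))G(Y,Y')$. Integration by parts gives
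\[
\phi^{(2)}=\int\big(\p_{Y'}\tilde G\,\phi_{Y'}+\alpha^2\tilde G\phi\big)\,dY' .
\]
We have $\|\phi_Y\|^2+\alpha^2\|\phi\|^2\le|\xi|^2\|w\|^2$. The explicit formula for $G$, together with $|\chi_R'|\le C/Y'$, gives
\[
|\p_{Y'}\tilde G|+\alpha\tilde G\le C\min(1,Y/Y').
\]
The function $\tilde G$ vanishes for $2/R\le Y'\le R$. Hence the square of the $L^2$ norm of the left side is at most $C(1+Y^2)/R$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

We apply $f\mapsto f_\beta$ to the equations and test with the corresponding terms of $\cE$.

\smallskip
\textbf{Step 1: The velocity.} Only horizontal derivatives occur, so the pressure drops out. By \eqref{leib} and Proposition \ref{propb}(ii), the commutator with $b_h\cdot\nabla_h$ contributes at most $K\cE_+$. Indeed, the factor $1/\sigma$ in \eqref{leib} is cancelled by $[b_h]'\le K\sigma$.

For the commutator with $b_3\p_y$, use $|\p_yw|\le|\omega|+2|\nabla_hw|$ and $[\varphi_0^{-1}b_3]'\le K\sigma$. It contributes at most $K\cE_++C_*\cE$.

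In $w\cdot\nabla b$, all terms except $w_3\p_yb_h$ are bounded by $K\cE$. For that term we use Proposition \ref{propb}(iii). The part $b'$ gives $K\cE$. By \eqref{e2}, the parts $b''$ and $\ell^{-1}q_Y$ give $C(\theta+a)\cE_+$. By Lemma \ref{split}, the shear gives at most
\begin{align*}
M\|V_Y\phi\|_{19/2,h}\|w\|_{21/2,h}&\le CM\big(\|\psi\zeta\|_{19/2,h}+R^{-1/2}\|w\|_{21/2,h}\big)\|w\|_{21/2,h}\\
&\le C\big(M^{-1}+MR^{-1/2}\big)\cE_+ .
\end{align*}

\smallskip
\textbf{Step 2: The vorticity.} The weight of $\p^\beta\omega$ is a multiple of $\varphi_0\varphi^n$, where $n=\beta_3$. It vanishes on the wall, so there are no boundary terms.

In the viscous term, the derivative of the weight gives an error. For $n\ge1$ we have $(\varphi_0\varphi^n)'\le\frac{n+1}{10}\varphi_0\varphi^{n-1}$. The error is then bounded by $\sigma\nu\|\varphi_0(\p_y\omega)_{\beta-e_3}\|_{L^2}\|\varphi_0(\p_y\omega)_\beta\|_{L^2}/2$, and is absorbed because $\sigma\le2^{-10}$. For $n=0$ the error is at most $2\nu\|\omega_\beta\|_{L^2}\|\varphi_0\p_y\omega_\beta\|_{L^2}$. It is absorbed by the two parts of $\cD$, thanks to the factor $M^{-4}$.

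The commutator with $b_h\cdot\nabla_h$ contributes $K\cE_+$ as before. The term $b_3\p_y$ produces a commutator and a derivative of the weight. On $y\ge2y_1$ we have $\varphi_0\le20\varphi$, so both are bounded by $K\cE_+$. On $y\le2y_1$ we have $[b_3]\le2K\theta L\ell$, so they are bounded by
\[
K\cE+C\theta L\,\cD^{1/2}\cE^{1/2}\le\frac1{10}\cD+(K+C\theta^2L^2)\cE .
\]
Finally, Proposition \ref{propb} and Lemma \ref{elliptic} give
\[
\|\varphi_0S\|_{19/2}\le C(M+a)\big(\|w\|_{21/2,h}+\|\varphi_0\omega\|_{19/2}\big).
\]
Here every normal derivative of $b_h$ is matched by a factor $\varphi_0$. For $w_3\p_y\Gamma$, the second factor comes from \eqref{e2}. In the part of that term containing $q_{YY}$, we use the $L^\infty_y$ bound in \eqref{e2} and $\|Y^{3/2}q_{YY}\|_{L^2_Y}\le Ca$. Hence $S$ contributes at most $C(M^{-1}+a)\cE_++C_*(1+a^2)\cE$.

\smallskip
\textbf{Step 3: The unknown $\zeta$.} Write $f^\perp=(-f_2,f_1)$ and $B=\p_yb_h$. Then $\Gamma_h=B^\perp-(\nabla_hb_3)^\perp$. We use the identity
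\[
\omega_3B+(B^\perp\cdot\nabla_h)w_h=\nabla_h(B^\perp\cdot w_h)-\sum_{j=1,2}w_j\nabla_hB_j^\perp .
\]
It shows that
\[
S_h=\nabla_h(B^\perp\cdot w_h)-w_3\p_yB^\perp+S',
\]
where $S'$ is a sum of terms of the types
\[
w_h\nabla_hB,\quad\omega_h\nabla_hb_h,\quad\Gamma_3\p_yw_h,\quad\nabla_hb_3\,\nabla_hw_h,\quad w\cdot\nabla\nabla_hb_3 .
\]
Apply $\ell\,\mathsf c$ to \eqref{oeq}, where $\mathsf cf=\p_2f_1-\p_1f_2$. The gradient disappears, and we obtain
\begin{equation}\label{zeta}
(\p_t+b\cdot\nabla-\nu\Delta)\zeta=\dv_h\big(\phi\,\p_Y^2b_h\big)+\ell\,\mathsf c\big(S'+N-\curl F^b\big)-\ell\,[\mathsf c,b\cdot\nabla]\omega .
\end{equation}
We test this with $\psi^2\zeta$ in the norm $\|\cdot\|_{9,h}$.

On the support of $\psi$ we have $\ell\le C_*\varphi_0$ and $[b_3]\le C_*\ell$. Therefore the terms $\ell\,\mathsf cS'$, $\ell[\mathsf c,b\cdot\nabla]\omega$ and $b_3\p_y\zeta$ all satisfy $\|\psi(\cdot)\|_{9,h}\le C_*(1+a)X$. They contribute at most $\frac1{10}\cD+C_*(1+a^2)\cE$.

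The viscous term is a nonnegative quantity up to an error $C\|\psi_Y\zeta\|^2_{9,h}\le C_*\|\varphi_0\omega\|_{10}^2$. Also $|\p_t\psi|\le C_*\psi$. These contribute $C_*\cE$. The commutator with $b_h\cdot\nabla_h$ gives $K\cE_+$.

It remains to treat $\dv_h(\phi\,\p_Y^2b_h)$, where $\p_Y^2b_h=-Mme+q_{YY}+o(1)$ on the support of $\psi$. The last part contributes $o(1)\cE_+$ as $\nu\downarrow0$. For the shear, $\psi^2m=\chi_R$. By Lemma \ref{split}, in each mode,
\[
\Big|\operatorname{Re}\,iM\xi_1\int\phi\,\chi_R\bar\zeta\,dY\Big|=\Big|\operatorname{Re}\,iM\xi_1\int\phi^{(2)}\chi_R\bar\zeta\,dY\Big|\le CMR^{-1/2}|\xi|^2\|w\|\|\psi\zeta\| .
\]
Thus the shear contributes at most $CM^3R^{-1/2}\cE_+$.

For the part $q_{YY}$, note that $\min(Y,1)^2\psi^2\le C\varpi$. Lemma \ref{split} gives
\[
\|\psi\phi\,q_{YY}\|_{19/2,h}\le Ca\|\psi\zeta\|_{19/2,h}+Ca_R\|w\|_{21/2,h},
\]
where
\[
a_R(t)=R^{-1/2}\big\|(1+Y)\psi\,e^{r|D|/8}q_{YY}\big\|_{L^2(dx\,dY)} .
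\]
This contributes at most $C(a+M^2a_R)\cE_+$. The function $R^{-1}(1+Y)^2\psi^2$ is bounded by $C\varpi$ and tends to zero pointwise as $R\to\infty$. By \eqref{qbound} and dominated convergence,
\begin{equation}\label{aR}
\int_0^Ta_R^2\,dt\to0\qquad\text{as }R\to\infty,\text{ for fixed }M .
\end{equation}

\smallskip
\textbf{Step 4: Conclusion.} Since $\ell\psi\le C_*\varphi_0$, the estimate \eqref{nonlin} controls the quadratic terms in all three steps. The source terms are handled in the same way. Let
\[
\mathcal F=\|F^b\|_{10}^2+\|\varphi_0\curl F^b\|_{10}^2 ,
\]
and let $K_1$ be the sum of the constants $K$ that multiply $\cE_+$ above. We have shown that
\begin{equation}\label{final}
\frac12\frac{d\cE}{dt}+\lambda(\cE_+-\cE)+\frac12\cD\le(K_1+\mu)\cE_++\big(C\theta^2L^2+C_*(1+a^2)\big)\cE+C_*\mathcal F,
\end{equation}
where
\[
\mu=C\big(\theta+a+M^3R^{-1/2}+M^2a_R\big)+o(1)+C_*\ell^{-1/2}LX .
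\]
Set $\lambda=K_1+\mu$, and choose the parameters in the following order.
\begin{enumerate}
\item Take $M$ so large that $C\int_0^T(\theta+a)\,dt\le1/4$ and $2CT\theta^2L^2\le\frac1{10}\log(1/\ell)$. This is possible by \eqref{qbound} and the definition of $L$.
\item Take $\Lambda$ as in Proposition \ref{propb}.
\item Take $R$ so large that $C\int_0^T(M^3R^{-1/2}+M^2a_R)\,dt\le1/4$. This is possible by \eqref{aR}.
\item Take $\nu$ small.
\end{enumerate}
As long as $\int\mu\,dt\le1$ we have $\sigma\ge\sigma_*$. Gronwall's inequality and \eqref{source} then give
\begin{equation}\label{result}
\sup\cE+\int\cD\,dt\le C_*\ell^{4/3-1/10}\le\ell^{6/5}.
\end{equation}
Hence $\int\ell^{-1/2}LX\,dt\le C\ell^{1/10}L\to0$, and so $\int\mu\,dt\le3/4$. By continuity, \eqref{result} holds as long as the strong solution exists in $[0,T]$.

To justify the infinite sums, truncate them at $|\beta|\le n$. The derivatives of order $n+1$ that occur are absorbed by the dissipation and by the term $\lambda(\cE_+-\cE)$, after adding to $\lambda$ a quantity whose time integral is $O_\nu(1/n)$. Then let $n\to\infty$.

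Finally, $\|w\|_{L^\infty}^2\le C\ell^{-1}\cE^{1/2}\cD^{1/2}$. So \eqref{result} bounds $u^\nu$ in $L^4_tL^\infty_x$, uniformly in $\nu$. By Serrin's criterion, the strong solution exists on $[0,T]$. By Proposition \ref{propb}(i),
\[
\sup_{t\le T}\|u^\nu-u^E\|_{L^2}\le C_*\ell^{1/3}+\ell^{3/5}\le C_*\nu^{1/6}.
\]
This proves Theorem \ref{thmA}. \qed

\appendix
\section{Gaussian Hardy inequalities}

Here $\varpi=e^{Z^2/4}$, the norm $\|\cdot\|$ is that of $L^2(\R_+,\varpi\,dZ)$, and $\cG$, $\cA$, $V$ are as in Section \ref{secP}.

\begin{lemma}\label{gauss}
For $f\in H^1_\varpi$ and $0<\lambda\le1$,
\begin{gather}
\|(1+Z)f\|+\|\varpi^{1/2}f\|_{L^\infty}\le C\|f'\|,\qquad\|\cG f\|^2=\|f'\|^2-\frac12\|f\|^2,\label{hardy}\\
\|f\|^2\le C\lambda^2\|f'\|^2+C\lambda^{-1}\|V^{1/2}f\|^2 .\label{interp}
\end{gather}
The map $\cG$ is an isomorphism from $\{f\in H^1_\varpi:f(0)=0\}$ onto $L^2_\varpi$. For $f(0)=0$, the norms $\|f\|_{H^2}$, $\|\cA f\|$ and $\|\cG f\|_{H^1}$ are equivalent, and
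\[
\|f\|\le C\|\cG f\|_{L^1(0,1)}+C\|V^{1/2}\cG f\| .
\]
\end{lemma}

\begin{proof}
For $\tilde f=\varpi^{1/2}f$, integration by parts gives
\[
\|f'\|^2=\int_0^\infty\Big(|\tilde f'|^2+\Big(\frac{Z^2}{16}+\frac14\Big)|\tilde f|^2\Big)dZ .
\]
This proves the inequality in \eqref{hardy}. The identity there is another integration by parts. For \eqref{interp}, use the Poincar\'e inequality on $(0,2\lambda)$, and $V\ge c\lambda$ for $Z\ge\lambda$.

If $f(0)=0$, the first odd eigenvalue of the harmonic oscillator gives $\|f\|\le\|f'\|$. Hence $\|f'\|^2\le2\|\cG f\|^2$. The inverse of $\cG$ is $G\mapsto V'\int_0^ZG/V'$, first for compactly supported $G$ and then by density. Splitting $G$ at $Z=1$ gives the last inequality. The equivalence of norms follows from $\cA f=-\cG f'=-(\cG f)'+f/2$, from \eqref{hardy}, and from $\|f'\|^2=\la\cA f,f\ra$.
\end{proof}

\end{document}
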